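\documentclass{article}

\usepackage[a4paper,hmargin=2.8cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}
\usepackage{hyperref}

\newcommand{\RE}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inv}[1]{\frac{1}{#1}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\ang}[1]{\langle #1 \rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{Near-Linear Width Computation in Three Dimensions\protect\\ and Related Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider four classical problems of geometric optimization: (i)~the width of a point set in $\RE^3$, (ii)~the minimum-width annulus of a planar point set, (iii)~the penetration depth of two convex polytopes in $\RE^3$, and (iv)~the vertical distance between two polyhedral terrains. For inputs of size $n$ with polynomially bounded integer coordinates, we lower the time needed to solve them exactly\\
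(i)--(iii) from $O(n^{3/2+\alpha})$ to $O(n^{1+\alpha})$, and\\
(iv) from $O(n^{4/3+\alpha})$ to $O(n^{1+\alpha})$,\\
where $\alpha>0$ is any constant. The earlier bounds date from 1994--2000. For arbitrary real coordinates, we obtain $(1+\eps)$-approximations to (i) and (ii) in $O(n/\eps^{\alpha})$ time. All the algorithms are deterministic.

The results follow from a single algorithm, which minimizes the sum of two functions over the vertices of the overlay of two planar maps without constructing the overlay. It rests on a rigidity property of two families of polynomial curves, one passing above the other. The near-contacts between the families can be covered by groups of near-linear total size, each of which lies close to one polynomial surface.
\end{abstract}

\section{Introduction} \label{s:intro}

An $\eps$-kernel of a point set is a subset that has nearly the same extent in every direction~\cite{AHV04}. Arya, da Fonseca, and Mount~\cite{AFM17} and, independently, Chan~\cite{Cha17} gave fast constructions of kernels of optimal size. What limits the method now is the size itself. A kernel in $\RE^3$ may need $\Omega(1/\eps)$ points, so it may save nothing once $\eps<1/n$, and one must fall back on exact algorithms. For the width and the minimum-width annulus, two of the main applications of kernels, the exponent of the best exact algorithms has stayed at $3/2$ for thirty years.

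In this paper we solve both problems in time linear in $n$, with only an arbitrarily small power of $1/\eps$ as overhead. The error may therefore be any inverse polynomial in $n$. This is enough to find the exact optimum in near-linear time when the coordinates are $O(\log n)$-bit integers. We do not obtain near-linear exact algorithms for arbitrary real coordinates, and that question remains open.

In all statements, $\alpha>0$ is a constant that may be chosen freely, and the hidden constant factors, which are very large, depend on it. We take $0<\eps<1/2$. An input is \emph{$U$-bounded}, for $U\ge 2$, if its coordinates are integers of absolute value at most $U$. Running times refer to the real RAM with square roots.

Section~\ref{ss:fit} states the results on width and annuli. Section~\ref{ss:overlay} states the remaining results and the general theorem behind all of them, and Section~\ref{ss:tech} outlines the proof.

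\subsection{Shape-Fitting Results} \label{ss:fit}

\subparagraph{Width.}
The \emph{width} of a set of $n$ points in $\RE^3$ is the least distance between two parallel planes that enclose it. Houle and Toussaint~\cite{HoT88} computed it in $O(n^2)$ time. Chazelle et al.~\cite{CEGS93} lowered the exponent to $8/5+\alpha$, and Agarwal, Aronov, and Sharir~\cite{AAS97} to $17/11+\alpha$. The best bound we know of, even for polynomially bounded coordinates, is the $O(n^{3/2+\alpha})$ expected time of Agarwal and Sharir~\cite{AgS96}.

Approximation algorithms~\cite{Cha02,AHV04} culminated in the $O(n\log\inv\eps+1/\eps^{1+\alpha})$ bound of Arya, da Fonseca, and Mount~\cite{AFM18}, which builds on~\cite{AFM17}. For $\eps\le n^{-3/2}$, neither approach improves on $n^{3/2}$. We prove the following.

\begin{theorem} \label{thm:width}
A slab that encloses $n$ given points of $\RE^3$, and whose width is at most $1+\eps$ times the minimum, can be found in $O(n/\eps^{\alpha})$ time. If the points are $U$-bounded, a slab of exactly minimum width can be found in $O(nU^{\alpha})$ time.
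\end{theorem}

For $U=n^{O(1)}$, rescaling $\alpha$ turns the second bound into $O(n^{1+\alpha})$. The same applies to the other exact bounds below.

\subparagraph{Minimum-Width Annulus.}
An \emph{annulus} is the region between two concentric circles, and its width is the difference of their radii. As usual, a strip counts as an annulus centered at infinity. The least width of an enclosing annulus is the standard measure of the roundness of a planar point set. Agarwal, Sharir, and Toledo~\cite{AST94} computed it in $O(n^{8/5+\alpha})$ time, and the best known bound is again $O(n^{3/2+\alpha})$ expected time~\cite{AgS96}. It can be approximated in $O(n\log n+n/\eps^2)$ time~\cite{AAHS00} or in $O(n+1/\eps^{O(1)})$ time~\cite{Cha02,AHV04}.

\begin{theorem} \label{thm:annulus}
An annulus that encloses $n$ given points of $\RE^2$, and whose width is at most $1+\eps$ times the minimum, can be found in $O(n/\eps^{\alpha})$ time. If the points are $U$-bounded, an annulus of exactly minimum width can be found in $O(nU^{\alpha})$ time.
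\end{theorem}

\subsection{Overlay Results} \label{ss:overlay}

\subparagraph{Penetration Depth.}
The \emph{penetration depth} of two convex polytopes with intersecting interiors is the length of the shortest translation that makes their interiors disjoint. In $\RE^3$, Agarwal et al.~\cite{AGHRS00} compute it in $O(n^{3/2+\alpha})$ expected time.

\begin{theorem} \label{thm:depth}
The penetration depth of two convex polytopes in $\RE^3$ with a total of $n$ vertices, all $U$-bounded, can be computed in $O(nU^\alpha)$ time.
\end{theorem}

\subparagraph{Terrains.}
A \emph{terrain} is the graph of a continuous function that is linear on each triangle of a triangulated polygon. Chazelle et al.~\cite{CEGS94} showed how to find the vertical distance between two terrains in $O(n^{4/3+\alpha})$ time. Erickson~\cite{Eri95} surveys a family of related problems on lines in space whose complexity was believed to be about $n^{4/3}$. Moroz and Aronov~\cite{MoA16} computed the $L_2$ distance between two terrains in near-linear time, by an algebraic method specific to integrals. We obtain a near-linear bound for the extreme values.

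\begin{theorem} \label{thm:terrain}
Let $f$ and $g$ define terrains over the same polygon with a total of $n$ vertices, all $U$-bounded. The minimum and the maximum of $f-g$ can be computed in $O(nU^\alpha)$ time. In particular, this time suffices to decide whether the terrains intersect.
\end{theorem}

\subparagraph{Overlay Minimization.}
Consider red and blue segments in the plane, where segments of the same color have disjoint relative interiors. Each segment is parametrized affinely by $[0,1]$ and carries a function $\varphi$. We call $\varphi$ \emph{tame} if it is smooth on $(0,1)$, each fixed derivative can be evaluated in constant time, and
\[
  |\varphi^{(j)}(\theta)| ~\le~ j!\left(\frac{2}{\min(\theta,1-\theta)}\right)^{j}
  \qquad\text{for all } j\ge 0 \text{ and } 0<\theta<1.
\]
A \emph{crossing} is a common point of the relative interiors of a red and a blue segment that are not parallel. Its \emph{value} is the sum of their two functions at this point. It is \emph{$\eps$-interior} if both of its parameters lie in $[\eps,1-\eps]$. There may be $\Theta(n^2)$ crossings, and all of them may be nearly optimal.

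\begin{theorem} \label{thm:overlay}
Suppose that $n$ red and blue segments as above carry tame functions. In $O((n\log^2 n)/\eps^\alpha)$ time, we can either find a crossing whose value exceeds that of every $\eps$-interior crossing by at most $\eps$, or report that no $\eps$-interior crossing exists.
\end{theorem}

The disjointness is needed in both colors. If the blue segments could cross each other, the problem would include Hopcroft's problem of detecting a point-line incidence. To see this, turn each point into a short red segment centered at it, with $\varphi=(\theta-\frac12)^2$, and give the lines $\varphi=0$.

\subsection{Techniques} \label{ss:tech}

Like the earlier exact algorithms, we start by splitting the crossings into complete bipartite groups~\cite{CEGS94}. Those algorithms then treat the segments of one color as points, and the others as surfaces, in a parameter space. We instead keep using the fact that segments of one color do not cross. After the segments are cut into short pieces, this makes every group an almost perfect grid. Each row and column of the grid carries a polynomial, and we seek the crossing with the least sum. We call such a grid a \emph{weave} (Section~\ref{s:prelim}).

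Subtracting a bivariate polynomial from the rows and adding it to the columns changes no sum. We show that the nearly optimal crossings can be covered by subgrids, each row and column lying in few of them, in which such a transfer makes all the polynomials small. We then magnify each subgrid and repeat. This pattern of solving a coarse instance, renormalizing the parts, and bootstrapping is borrowed from the kernel construction of~\cite{AFM17}.

The main work is to find the subgrids (Sections~\ref{s:sheets} and~\ref{s:patches}). Two nearby columns that each come close to the optimum in $k+1$ common intervals must be almost equal, because their difference has degree $k$ and nearly vanishes $k+1$ times. This is the alternation argument familiar from lower envelopes~\cite{ShA95}. Rows that meet $k+1$ such groups of columns are then close to a common surface, by interpolation. Either this happens repeatedly and the fit becomes very accurate, or most columns branch rarely as we subdivide and can be handled cheaply. The conclusion resembles bivariate low-degree testing~\cite{PoS94}. There the rows and columns must agree on a large part of the grid. Here one lies above the other, and far sparser agreement suffices.

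In Section~\ref{s:overlay} we account for the imperfection of the grids and prove Theorem~\ref{thm:overlay}. The other theorems are derived in Section~\ref{s:reductions}.

\section{Geometric Preliminaries} \label{s:prelim}

Let $k\ge1$ be a constant, on which hidden factors may depend. We write $|I|$ for the length of an interval $I$. A \emph{surface} is a polynomial $T(s,t)$ of degree at most $k$ in each variable.

\begin{lemma} \label{lem:poly}
Let $p$ be a polynomial of degree at most $k$, let $I$ be an interval, and let $N \ge 1$.
\begin{enumerate}
\item[$(a)$] If $|p|\le M$ on $I$, then $|p|=O(M)$ and $|p'|=O(M/|I|)$ on the concentric interval of length $5|I|$.
\item[$(b)$] If $|p|\le M$ at $k+1$ points of $I$ that are pairwise at least $|I|/N$ apart, then $|p|=O(N^kM)$ on $I$.
\end{enumerate}
\end{lemma}

Part (a) is the equivalence of norms in a finite-dimensional space, after rescaling $I$. Part (b) holds because the Lagrange basis polynomials of the points are at most $N^k$ in absolute value on $I$. We also apply part (a) to surfaces, one variable at a time.

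\subsection{Weaves and Patches}

A \emph{weave} of degree $k$ consists of finitely many \emph{rows} and \emph{columns}, and its \emph{size} is their total number. A row $x$ has a position $s_x\in[0,1]$ and a polynomial $f_x(t)$. A column $y$ has a position $t_y\in[0,1]$ and a polynomial $g_y(s)$. The polynomials have degree at most $k$ and absolute value at most $1$ on $[0,1]$. Positions need not be distinct. The \emph{value} of a pair is
\[
  V(x,y) ~=~ f_x(t_y)+g_y(s_x).
\]
The pair is \emph{$\delta$-tight} if its value is within $\delta$ of the minimum over all pairs.

A \emph{$\delta$-patch} consists of a set $A$ of rows, a set $B$ of columns, intervals $I,J\subseteq[0,1]$ of length at least $\delta$ that contain the positions of $A$ and of $B$ respectively, a surface $T$ with $|T|\le1/\delta$ on $I\times J$, and a number $c$, such that
\begin{align*}
  |f_x(t)-T(s_x,t)| &~\le~ \sqrt\delta &&\text{for all } x\in A,\ t\in J,\\
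  |g_y(s)+T(s,t_y)-c| &~\le~ \sqrt\delta &&\text{for all } y\in B,\ s\in I.
\end{align*}
A \emph{$\delta$-cover} is a family of $\delta$-patches whose sets $A\times B$ together contain every $\delta$-tight pair. Its \emph{load} is the largest number of patches that share a row or a column. Patches with $A$ or $B$ empty are discarded.

\subsection{Bundles}

We return to the segments of Theorem~\ref{thm:overlay}. Let $0<\eta\le1/20$. A closed subsegment of an input segment is an \emph{$\eta$-short piece} if, for any two of its points $P,P'$ and any $|\theta|\le1/\eta$, the point $P+\theta(P'-P)$ lies in the relative interior of the input segment. Two pieces \emph{cross} if they meet and are not parallel. A \emph{bundle} is a set of pairwise disjoint red pieces together with a set of pairwise disjoint blue pieces, such that every red one crosses every blue one. The next lemma is provided by the hereditary segment tree of Chazelle et al.~\cite{CEGS94}.

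\begin{lemma} \label{lem:bundles}
Consider $n$ red and blue pieces, where pieces of the same color are disjoint. In $O(n\log^2n)$ time we can compute bundles of total size $O(n\log^2n)$ such that every crossing pair occurs in one of them.
\end{lemma}

A bundle of short pieces is nearly a grid, whatever the lengths and angles involved. Note that the following lemma applies equally to each sub-bundle, in its own coordinates.

\begin{lemma} \label{lem:frame}
Consider a bundle of $\eta$-short pieces with at least two of each color. In linear time we can find affine coordinates $(s,t)$, a number $s_x$ for each red piece $x$, and a number $t_y$ for each blue piece $y$, such that:
\begin{enumerate}
\item[$(a)$] The numbers $s_x$ have minimum $0$ and maximum $1$, and so do the numbers $t_y$.
\item[$(b)$] The point $x\cap y$ differs from $(s_x,t_y)$ by at most $2\eta$ in each coordinate.
\end{enumerate}
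\end{lemma}

\begin{proof}
Fix a red piece $x_0$ and a blue piece $y_0$. Choose coordinates with $s$ constant on $x_0$ and $t$ constant on $y_0$. Let $s_x$ be the $s$-coordinate of $x\cap y_0$, and let $t_y$ be the $t$-coordinate of $x_0\cap y$. The numbers $s_x$ are distinct, as are the numbers $t_y$, so we can scale and translate to obtain (a).

Part (b) is trivial if $x=x_0$ or $y=y_0$. Otherwise, rescale the two axes temporarily so that $x_0\cap y_0=(0,0)$, $x\cap y_0=(1,0)$, and $x_0\cap y=(0,1)$. Write $x\cap y=(p,q)$. If $q\ne1$, the lines supporting $y_0$ and $y$ meet at
\[
  \frac{p}{1-q}\,(1,0) ~=~ (0,1)+\frac{1}{1-q}\,(p,\,q-1).
\]
If $|1-q|\ge\eta\max(1,|p|)$, then shortness places this point in the relative interiors of two different blue input segments, which is impossible. Hence $|1-q|<\eta\max(1,|p|)$, and symmetrically $|1-p|<\eta\max(1,|q|)$. Thus $M=\max(1,|p|,|q|)$ satisfies $M\le1+\eta M$, so $M\le2$ and both $p$ and $q$ are within $2\eta$ of $1$. Undoing the temporary rescaling multiplies these errors by $|s_x-s_{x_0}|\le1$ and $|t_y-t_{y_0}|\le1$.
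\end{proof}

\section{Hierarchy of Surfaces} \label{s:sheets}

In this section we prove the rigidity property on which everything else depends. Fix a constant $0<\beta\le1$, and define the constants
\[
  K=\lceil 8k/\beta\rceil,\qquad a=\lceil 16(k+1)^2/\beta\rceil,\qquad D=\lceil 8K/\beta\rceil,\qquad m=aD.
\]
Let $\delta>0$ be sufficiently small in terms of the constants, and put $N=\lfloor\delta^{-1/m}\rfloor$ and $\tau=N^{-a}$. Then $\delta\le N^{-m}=\tau^D\le2\delta$. Hidden factors may depend on $k$ and $\beta$, but not on $\delta$ or $N$.

Partition $[0,1]$ recursively into $N$ equal intervals. The resulting intervals are \emph{cells}, and those of length $N^{-l}$ have \emph{level} $l$. Two children of a cell are \emph{separated} if they are distinct and not adjacent. Among any $2j-1$ children there are $j$ that are pairwise separated.

We work with rows and columns as in a weave, except that the column polynomials need only be bounded by $O(1)$. We are also given a cell $J$ and a set $E$ of pairs whose columns have positions in $J$. We assume that, for a constant $c_0$,
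\begin{equation} \label{eq:onesided}
  V(x,y)\ge-c_0\delta \ \text{ for all pairs,} \qquad V(x,y)\le c_0\delta \ \text{ for all } (x,y)\in E.
\end{equation}
A \emph{sheet} over $J$ is a set $A$ of rows together with a surface $T$, such that $|T|=O(N^k)$ on $[0,1]\times J$ and
\[
  |f_x(t)-T(s_x,t)| ~=~ O(N^{2k}\delta) \qquad\text{for all } x\in A,\ t\in J.
\]

A \emph{tuple} is a sequence $(x;y_1,\dots,y_K)$ such that every $(x,y_i)$ is in $E$ and the positions of $y_1,\dots,y_K$ lie in pairwise separated children of $J$. Its \emph{class} is the sequence $(J_1,\dots,J_K)$ of the cells of length $\tau|J|$ that contain these positions. Within a class, a column can occur in only one place $i$, which we call its \emph{index}.

For each class we build a tree. A node has a cell $I$ of level at most $m$, a counter $j$, a surface $T$, and a nonempty set $Z$ of tuples whose rows have positions in $I$. The root has $I=[0,1]$, $j=0$, $T=0$, and all the tuples of the class. A node with $j=2D$ is a leaf. Any other node is processed as follows.

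\begin{enumerate}
\item Classify the columns that occur in $Z$. If $I$ has level less than $m$, call $y$ \emph{rich} if the tuples of $Z$ that contain $y$ have rows in at least $2k+1$ children of $I$. Choose $k+1$ pairwise separated children among these. Together with the index of $y$, they form its \emph{signature}. If $I$ has level $m$, every column is rich, and its signature is just its index.

\item Take the tuples that have at least $k+1$ rich columns, and group them by the signatures of their first $k+1$ rich columns. From each group pick one tuple, and let $y^*_0,\dots,y^*_k$ be its first $k+1$ rich columns. Let $L_0,\dots,L_k$ be the Lagrange basis polynomials for their positions, and define
\[
  T'(s,t) ~=~ -\sum_{i=0}^k L_i(t)\,g_{y_i^*}(s).
\]
Send the group to a child with cell $I$, counter $j+1$, and surface $T'$. We call this move a \emph{refit}.

\item Distribute the other tuples according to the child of $I$ that contains the position of their row. Each nonempty part goes to a child node with that smaller cell and with the same $j$ and $T$. We call this move a \emph{descent}.
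\end{enumerate}

No descent occurs at level $m$, since $K\ge k+1$. Each tuple therefore reaches a leaf after $2D$ refits and at most $m$ descents. The next lemma shows that every refit greatly improves the accuracy of the surface.

\begin{lemma} \label{lem:refit}
The rows that occur at a leaf, together with its surface, form a sheet over $J$.
\end{lemma}

\begin{proof}
The positions used in Step~2 are at least $|J|/N$ apart, so every surface in the tree is $O(N^k)$ on $[0,1]\times J$. Define $w_0=1$ and $w_{j+1}=c_1N^{2k}(\delta+\tau w_j)$ for a suitable constant $c_1$. We claim that, at any node with counter $j$, every row $x$ that occurs in $Z$ satisfies
\begin{equation} \label{eq:fit}
  |f_x(t)-T(s_x,t)| ~\le~ w_j \qquad\text{for all } t\in J.
\end{equation}
Since $a/2>2k$, we have $c_1N^{2k}\tau\le\sqrt\tau\le1/2$. Hence $w_{2D}\le\tau^D+2c_1N^{2k}\delta=O(N^{2k}\delta)$, and the claim implies the lemma.

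The claim holds at the root and is preserved by descents. Consider a refit from a node where it holds. Take a tuple of the group, let $x$ be its row, and let $y$ be one of its first $k+1$ rich columns. Let $y^*$ be the column among $y_0^*,\dots,y_k^*$ with the same signature as $y$. Define a polynomial of degree at most $k$ by
\[
  p(s) ~=~ \big(g_y(s)+T(s,t_y)\big)-\big(g_{y^*}(s)+T(s,t_{y^*})\big).
\]
The two columns have the same index, so $|t_y-t_{y^*}|\le\tau|J|$. For any row $x'$ that occurs in $Z$, \eqref{eq:fit} and Lemma~\ref{lem:poly}(a) show that $f_{x'}(t)-T(s_{x'},t)$ changes by $O(\tau w_j)$ between $t_y$ and $t_{y^*}$. Therefore
\begin{equation} \label{eq:compare}
  V(x',y)-V(x',y^*) ~=~ p(s_{x'})+O(\tau w_j).
\end{equation}
By \eqref{eq:onesided}, there is a quantity $\Delta=\Theta(\delta+\tau w_j)$ such that $p(s_{x'})\le\Delta$ whenever $(x',y)\in E$, and $p(s_{x'})\ge-\Delta$ whenever $(x',y^*)\in E$.

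Suppose that $I$ has level less than $m$. Each of the $k+1$ children in the common signature contains the position of a row of each of these two kinds. By continuity, it contains a point where $|p|\le\Delta$. Lemma~\ref{lem:poly}(b) now gives
\begin{equation} \label{eq:close}
  |p| ~=~ O(N^k\Delta) \quad\text{on } I.
\end{equation}
If $I$ has level $m$, the same reasoning yields one point of $I$ where $|p|\le\Delta$. Since $|p|=O(N^k)$ on $[0,1]$, we have $|p'|=O(N^k)$ there. As $|I|\le2\delta$, \eqref{eq:close} holds in this case too.

Now apply \eqref{eq:compare} to $x'=x$. Since $|V(x,y)|\le c_0\delta$, we obtain $|V(x,y^*)|=O(N^k\Delta)$. This holds for each of $y^*=y_0^*,\dots,y_k^*$. By the definition of $T'$, the polynomial $f_x(t)-T'(s_x,t)$ takes the value $V(x,y_i^*)$ at $t=t_{y_i^*}$. By Lemma~\ref{lem:poly}(b), it is $O(N^{2k}\Delta)$ on all of $J$. This proves the claim for the child.
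\end{proof}

Next we assign sheets to columns. Whenever a tuple descends, at most $k$ of its $K$ columns are rich. Since it descends at most $m$ times, one of its columns $y$ is rich in at most $km/K$ of its descents. For every tuple we choose such a column $y$, \emph{assign} to $y$ the sheet of the leaf that the tuple reaches, and declare the pair formed by the tuple's row and $y$ to be \emph{settled}. The following lemma collects the properties of the construction.

\begin{lemma} \label{lem:sheets}
Assume \eqref{eq:onesided}. In time polynomial in $N$ and in the number of rows and columns, we can construct sheets over $J$, assign them to columns, and settle some pairs of $E$, so that:
\begin{enumerate}
\item[$(a)$] If $(x,y)$ is settled, then $x$ belongs to a sheet assigned to $y$.
\item[$(b)$] For each row, the columns of its unsettled pairs lie in at most $2K$ children of $J$.
\item[$(c)$] Each row belongs to $O(N^{3\beta m/8})$ sheets, and each column is assigned $O(N^{3\beta m/8})$ sheets. Rows and columns that do not occur in $E$ have none.
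\end{enumerate}
\end{lemma}

\begin{proof}
The time bound holds because $K$ and the depth of the trees are constants. Part (a) is immediate. If (b) failed, some tuple would consist of unsettled pairs only, but every tuple has a settled pair.

For (c), a leaf is determined by its class and its path from the root. There are at most $N^{aK}$ classes, $O(1)$ ways to interleave refits and descents, and $O(N^{(k+1)^2})$ choices at each refit. For the leaves that contain a given row, the position of the row determines every descent.

Now fix a column $y$, and consider the paths that lead to an assignment to $y$. There are $O(1)$ ways to specify which descents start at nodes where $y$ is rich. There are at most $km/K$ of these, with $N$ choices each. At any other descent, the tuples that contain $y$ have rows in at most $2k$ children, so there are $O(1)$ choices. Both counts are therefore
\[
  O\big(N^{\,aK+2D(k+1)^2+km/K}\big).
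\]
By the choice of the constants, each of the three terms in the exponent is at most $\beta m/8$.
\end{proof}

\section{Patch Construction} \label{s:patches}

We now construct covers of small load, first slowly and then, by bootstrapping, in near-linear time. The input is a weave of degree $k$ and size $n$, and the parameters are those of Section~\ref{s:sheets}.

\begin{enumerate}
\item Put two rows in the same bucket if their positions lie in the same cell of level $m$ and their coefficients agree after rounding down to multiples of $\delta$. Do the same for the columns, and choose a representative from each bucket. The coefficients are $O(1)$, so there are $\delta^{-O(1)}$ representatives. Replacing a pair by its representatives changes its value by $O(\delta)$.

\item Let $c$ be the least value of a pair of representatives. Let $E_0$ be the set of pairs of representatives with value at most $c+c_2\delta$. Here $c_2$ is a constant large enough that $E_0$ contains the representatives of every $\delta$-tight pair.

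\item Replace each representative column $y$ by $N$ copies, all with polynomial $g_y-c$. Place one copy in each child of the level-$m$ cell that contains $t_y$. Replace each pair of $E_0$ by its $N$ copies. Moving a column within its cell changes values by $O(\delta)$, so \eqref{eq:onesided} holds for the representative rows and the copies.

\item Visit the cells $J$ of levels $0,\dots,m$ from the top down. For each, apply Lemma~\ref{lem:sheets} to the copied pairs that are still unsettled and whose columns lie in $J$.

\item In every sheet, replace each representative row by its whole bucket. The result is still a sheet, because $|\partial T/\partial s|=O(N^k)$ on $[0,1]\times J$. Assign to each original column all the sheets that were assigned to copies of its representative.

\item For each sheet $(A,T)$ over a cell $J$, and each cell $I$ of level at most $m$, output a patch with intervals $I,J$, surface $T$, and number $c$. Its rows are those of $A$ with positions in $I$. Its columns are those $y$ to which the sheet is assigned and for which $I$ is a maximal cell on which the polynomial
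\[
  p_y(s) ~=~ g_y(s)+T(s,t_y)-c
\]
is at most $\sqrt\delta$ in absolute value.
\end{enumerate}

\begin{lemma} \label{lem:slow}
For all sufficiently small $\delta$, the above steps compute a $\delta$-cover of load at most $\delta^{-\beta}$ in $O(n\delta^{-b})$ time, where $b$ depends only on $k$ and $\beta$.
\end{lemma}

\begin{proof}
Steps 2--4 involve $\delta^{-O(1)}$ objects, and the other steps take $\delta^{-O(1)}$ time per row or column. Since $2k<m/2$, a quantity that is $O(N^{2k}\delta)$ is at most $\sqrt\delta$, and one that is $O(N^k)$ is at most $1/\delta$. Hence Step~6 produces $\delta$-patches.

Let $(x,y)$ be $\delta$-tight. Its representatives form a pair of $E_0$, whose $N$ copies occupy all the children of one cell of level $m$. As $N>2K$, Lemma~\ref{lem:sheets}(b) shows that some copy has been settled by the time this cell is finished. Thus $x$ lies in a sheet $(A,T)$ assigned to $y$. The cell $J$ of this sheet has level at most $m$, so it contains $t_y$. We have
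\[
  p_y(s_x) ~=~ \big(V(x,y)-c\big)-\big(f_x(t_y)-T(s_x,t_y)\big) ~=~ O(N^{2k}\delta).
\]
Since $|p_y'|=O(N^k)$, it follows that $|p_y|\le\sqrt\delta$ on the whole level-$m$ cell that contains $s_x$. This cell lies in a maximal cell $I$ with the same property, and the corresponding patch contains both $x$ and $y$.

It remains to bound the load. By Lemma~\ref{lem:sheets}(b), a row takes part in Step~4 for at most $(2K)^l$ cells of level $l$, which is $O(1)$ cells in all. It lies in at most $m+1$ patches per sheet, and so in $O(N^{3\beta m/8})$ patches.

A column receives sheets from $N$ copies and $m+1$ cells $J$. Fix one such sheet. If a maximal cell $I$ is not $[0,1]$, then $p_y$ is not constant, and the closure of the parent of $I$ contains one of the at most $2k$ solutions of $|p_y|=\sqrt\delta$. Hence there are $O(N)$ maximal cells. The column therefore lies in $O(N^{3\beta m/8+2})=O(N^{\beta m/2})$ patches. For small $\delta$, both counts are at most $\delta^{-\beta}$.
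\end{proof}

The exponent $b$ is large, but we can avoid paying for it by reaching the precision $\delta$ in many small steps.

\begin{lemma} \label{lem:fast}
Fix $k$ and $0<\beta\le1$. For all sufficiently small $\delta$, a $\delta$-cover of load at most $\delta^{-\beta}$ for a weave of degree $k$ and size $n$ can be computed in $O(n\delta^{-\beta})$ time.
\end{lemma}

\begin{proof}
Let $b$ be the exponent in Lemma~\ref{lem:slow} for $k$ and $\beta/2$. Choose an integer $L\ge\max(2,2b/\beta)$, and put $\sigma=\delta^{1/L}$. A $\sigma$-patch defines a new weave of degree $k$ on its rows and columns. Its polynomials are
\[
  \frac{f_x(t)-T(s_x,t)}{\sqrt\sigma} \qquad\text{and}\qquad \frac{g_y(s)+T(s,t_y)-c}{\sqrt\sigma},
\]
and the intervals $I$ and $J$ are rescaled to $[0,1]$. The value of a pair becomes $(V-c)/\sqrt\sigma$. Compute a $\sigma$-cover by Lemma~\ref{lem:slow}, form these weaves, and repeat on each of them, for $L$ rounds in all.

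After $l\le L-1$ rounds, a pair that was originally $\delta$-tight is $(\delta/\sigma^{l/2})$-tight in every weave that contains it. It is thus $\sigma$-tight and survives the next round.

Consider a patch of the last round. Let $T_0,\dots,T_{L-1}$ and $c_0',\dots,c_{L-1}'$ be the surfaces and numbers along its chain of ancestors, written in the original coordinates. Put $T=\sum_l\sigma^{l/2}T_l$ and $c=\sum_l\sigma^{l/2}c_l'$. With this choice the errors are at most $\sigma^{L/2}=\sqrt\delta$, the intervals have length at least $\sigma^L=\delta$, and $|T|\le2/\sigma\le1/\delta$ on their product. So we have a $\delta$-cover of the original weave. Its load is at most $\sigma^{-\beta L/2}=\delta^{-\beta/2}$. Each round takes $O(n\delta^{-\beta/2}\sigma^{-b})=O(n\delta^{-\beta})$ time.
\end{proof}

\section{Overlay Minimization} \label{s:overlay}

In this section we prove Theorem~\ref{thm:overlay}. A bundle of $\eta$-short pieces agrees with a weave only up to an error of $O(\eta)$, and we can afford only $\eta=\eps^{\Theta(\alpha)}$. We therefore work in a constant number of phases. Each gains a fixed power of $\eta$ and doubles the degree.

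The \emph{span} of a piece in a bundle is the smallest subsegment that contains all its crossings within the bundle. A bundle has \emph{degree} $k$ and \emph{height} $H$ if every piece carries a polynomial of degree at most $k$ that is at most $H$ in absolute value on its span. The value of a crossing in the bundle is the sum of the two polynomials there.

\begin{lemma} \label{lem:phase}
Fix $k$ and $0<\beta\le1$, and let $\eta$ be sufficiently small. Consider a bundle of $n$ pieces, all $\eta$-short and at least two of each color, with degree $k$ and height $H$. In $O(n\eta^{-\beta/4})$ time we can compute sub-bundles of total size at most $n\eta^{-\beta/4}$, equipped with new polynomials, such that:
\begin{enumerate}
\item[$(a)$] Each sub-bundle has degree $2k$ and height $\eta^{1/16}H$.
\item[$(b)$] Within a sub-bundle, the new and the old values of the crossings differ by a constant.
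\item[$(c)$] Every crossing of minimum value occurs in some sub-bundle.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the coordinates of Lemma~\ref{lem:frame}. The span of a red piece covers the range $2\eta\le t\le1-2\eta$, so $t$ is an affine parameter along it. Likewise, $s$ is an affine parameter along each blue piece. By Lemma~\ref{lem:poly}(a), for a suitable constant $C$ we can write their polynomials as $CHf_x(t)$ and $CHg_y(s)$ with $|f_x|,|g_y|\le1$ on $[0,1]$. Together with the positions $s_x$ and $t_y$, this is a weave. The value of the crossing $x\cap y$ is $CH\,(V(x,y)+O(\eta))$.

Put $\delta=\eta^{1/4}$. A crossing of minimum value gives an $O(\eta)$-tight pair, which is $\delta$-tight. Compute a $\delta$-cover by Lemma~\ref{lem:fast}, and form one sub-bundle per patch. This gives (c) and the bounds on time and size.

In the sub-bundle of a patch $(A,B,I,J,T,c)$, subtract from each red polynomial the restriction of $CH\cdot T$ to its piece. Add to each blue polynomial the restriction of $CH\cdot(T-c)$. These restrictions have degree at most $2k$. The value of every crossing decreases by exactly $CHc$, which gives (b).

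Finally, let $(s,t)$ lie on the span of a red piece $x$ in the sub-bundle. By Lemma~\ref{lem:frame}(b) and convexity, it is within $2\eta$ in each coordinate of a point $(s_x,t')$ with $t'\in J$. Since $|T|\le1/\delta$ on $I\times J$ and $|I|,|J|\ge\delta$, the gradient of $T$ is $O(1/\delta^2)$ between these two points. Hence
\[
  |f_x(t)-T(s,t)| ~\le~ |f_x(t')-T(s_x,t')|+O(\eta/\delta^2) ~=~ O(\eta^{1/8}).
\]
The blue pieces are treated in the same way. The new height is $O(\eta^{1/8}H)$, which is at most $\eta^{1/16}H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:overlay}]
Decreasing $\eps$ only strengthens the conclusion, so we may assume that $\eps$ is small, and an error of $O(\eps)$ suffices. Assume $\alpha\le1$, and let $q=\lceil4/\alpha\rceil$, $\eta=\eps^{1/q}$, and $\beta=\alpha/8$.

\begin{enumerate}
\item Cut the parameter range $[\eps,1-\eps]$ of each segment into $O(\eta^{-1}\log\inv\eps)$ closed intervals, whose lengths shrink geometrically toward the ends. Choose them so that the length of each is at most $\eta/4$ times its distance from $\{0,1\}$. The resulting pieces are $\eta$-short.

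\item On each piece, replace the function by its Taylor polynomial of degree $q$ at a point of the piece. By tameness, the error is at most $\eta^{q+1}\le\eps$.

\item Split the pieces of each color by the parity of their place along their segment, so that the pieces in each part are disjoint. Apply Lemma~\ref{lem:bundles} to the four red-blue combinations. This yields bundles of degree $q$ and height $2$ that contain every $\eps$-interior crossing.

\item Perform $16q$ phases. In each phase, if a bundle has only one piece of some color, list all its crossings and discard it. Replace every other bundle by the sub-bundles of Lemma~\ref{lem:phase}.

\item List one crossing of each remaining bundle. Return the listed crossing of least original value, or report that there is none.
\end{enumerate}

The degrees never exceed $2^{16q}q$, which depends only on $\alpha$. So Lemma~\ref{lem:phase} applies in every phase once $\eps$ is small enough.

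Measure values by the Taylor polynomials, and consider the least value of a crossing after Step~3. By Lemma~\ref{lem:phase}(b) and (c), a crossing with this value is either listed in Step~4 or lies in a remaining bundle. Such a bundle has height $2\eta^q=2\eps$, so the values of its crossings differ by at most $8\eps$. Adding the error of Step~2, the returned value exceeds that of any $\eps$-interior crossing by $O(\eps)$ at most.

After Step~3, the total size is $O(n\log^2n\cdot\eps^{-\alpha/4}\log^3\inv\eps)$. The phases multiply it by at most $\eta^{-4q\beta}=\eps^{-\alpha/2}$, and the running time is at most a constant times the resulting bound. This is $O((n\log^2n)/\eps^\alpha)$.
\end{proof}

\section{Reductions} \label{s:reductions}

It has long been known that the optima of our four problems occur at vertices of an overlay~\cite{HoT88,CEGS94,AgS96,AGHRS00}. What remains is to verify tameness and to control the precision.

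\begin{lemma} \label{lem:tame}
Let $\varphi(\theta)=\ell(\theta)-\|v+\theta v'\|$, where $\ell$ is affine and $v,v'$ are vectors. Suppose that on $[0,1]$ both terms are at most $M$ in absolute value and the second is monotone. Then $\varphi/(CM)$ is tame, for an absolute constant $C$.
\end{lemma}

\begin{proof}
The quadratic $\|v+\theta v'\|^2$ is either constant or has two conjugate roots. Their real part is its minimizer, which lies outside $(0,1)$. Hence $\varphi$ extends holomorphically to the strip $0<\mathrm{Re}\,\theta<1$, and its modulus there is $O(M)$ for $|\theta|\le2$. Apply Cauchy's estimate on the disk of radius $\min(\theta,1-\theta)/2$ about $\theta$.
\end{proof}

For the exact results we use a standard separation bound~\cite{BFMS00}. A real number obtained from $U$-bounded integers by a constant number of arithmetic operations and square roots is either zero or has absolute value between $U^{-O(1)}$ and $U^{O(1)}$. A $U$-bounded input has at most $(2U+1)^3$ distinct points, so factors of $\log n$ are absorbed by $U^\alpha$.

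We treat the width and the annulus together.

\begin{proof}[Proof of Theorems~\ref{thm:width} and~\ref{thm:annulus}]
We first put both problems in a common form. We define a set $S\subset\RE^3$ and, for each $p\in S$, a linear map $M_p$. For the width, $S$ is the input and $M_pu=u/2$. For the annulus, each input point $v\in\RE^2$ gives the point $p=(v,\|v\|^2)$ and the map $M_pu=(u_1,u_2)/2+u_3v$. In that case
\[
  \|M_pu\|^2 ~=~ (u_1^2+u_2^2)/4+u_3\ang{u,p}.
\]
Let $h(u)=\max_{p\in S}\ang{u,p}$, and let $r(u)=\|M_pu\|$ for a point $p$ that attains this maximum. In both problems, $r(u)$ does not depend on the choice of the maximizer, so $r$ is continuous. Moreover,
\begin{equation} \label{eq:dominate}
  \|M_pu\| ~\le~ r(u)+r(-u) \qquad\text{for all } p\in S.
\end{equation}
For $u\ne0$, define
\[
  W(u) ~=~ \frac{h(u)+h(-u)}{r(u)+r(-u)}.
\]
This is unchanged when $u$ is multiplied by a nonzero scalar. In the first problem, $W(u)$ is the width in direction $u$. In the second, let $u=(-2o,1)$, and let $R_1\ge R_2$ be the extreme distances from the point $o\in\RE^2$ to the input. Then $W(u)=(R_1^2-R_2^2)/(R_1+R_2)=R_1-R_2$. If $u_3=0$, then $W(u)$ is the width of the enclosing strip with normal $(u_1,u_2)$. In either problem, we seek the minimum $W^*$ of $W$. If $S$ is coplanar, the optimum is zero and is easily found, so assume that it is not.

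We next normalize. In $O(n)$ time, compute an affine map that places $\conv(S)$ between two balls of constant radii about the origin~\cite{BaH01,AHV04}. Apply it to $S$, and make the dual linear substitution for $u$ in the maps $M_p$. This preserves $W^*$ and \eqref{eq:dominate}. Scale all the maps $M_p$ by a common factor so that their largest Frobenius norm is $1$. The numerator of $W$ is now $\Theta(\|u\|)$. The denominator is at most $2\|u\|$, and by \eqref{eq:dominate} it is $\Omega(\|u\|)$ for some $u$. Hence $W^*=\Theta(1)$, and the denominator is $\Theta(\|u\|)$ at an optimal $u$.

For $0\le z=O(1)$, define
\[
  G_z(u)=h(u)-z\,r(u) \qquad\text{and}\qquad F_z(u)=G_z(u)+G_z(-u).
\]
The function $F_z$ is $O(1)$-Lipschitz, and $F_z(u)<0$ if and only if $W(u)<z$. We minimize it approximately on each facet of the cube $[-1,1]^3$. The normal fan of $\conv(S)$ induces a red convex subdivision of the facet, and its reflection through the origin induces a blue one. Each has $O(n)$ edges and is computed in $O(n\log n)$ time. On each cell of their overlay $F_z$ is concave, so its minimum is attained at a vertex of one of the subdivisions or at a crossing.

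Let the red edges carry $G_z(u)$ and the blue edges $G_z(-u)$. Split each edge at the minimizer of its term $\|M_pu\|$, unless that term is already monotone. By Lemma~\ref{lem:tame}, the functions become tame after division by a constant. Apply Theorem~\ref{thm:overlay}, and also evaluate $F_z$ at all $O(n)$ endpoints by planar point location. A crossing that is not $\eps$-interior lies within $O(\eps)$ of an endpoint. The best point $u$ found therefore satisfies $F_z(u)\le\min F_z+O(\eps)$.

Say that the test for $z$ \emph{succeeds} if $F_z(u)<0$. Success exhibits a direction with $W(u)<z$. If $z>W^*$, then $\min F_z\le-\Omega(z-W^*)$, so failure implies $z\le W^*+O(\eps)$. Bisection with $O(\log\inv\eps)$ tests thus finds $u$ with $W(u)\le(1+O(\eps))W^*$. After adjusting $\eps$ and $\alpha$, the time is $O((n\log^2n)/\eps^\alpha)$. If $n$ exceeds a suitable fixed power of $1/\eps$, we use the $O(n+1/\eps^{O(1)})$-time algorithms of~\cite{AHV04} instead. Otherwise $\log n=O(\log\inv\eps)$. This gives the bound $O(n/\eps^\alpha)$.

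For $U$-bounded input, omit the normalization. Call the endpoints and the crossings \emph{candidates}. They do not depend on $z$, and taking $z=W^*$ shows that one of them is optimal. Their coordinates, and the values of $W$ and of its denominator at them, are subject to the separation bound. So the constant factors above become $U^{O(1)}$, and the algorithm returns a candidate $u$ with $W(u)\le W^*+\eps U^{O(1)}$. Distinct values of $W$ at candidates differ by at least $U^{-O(1)}$. Taking $\eps=U^{-C}$ for a large enough absolute constant $C$ forces $W(u)=W^*$. Replacing $\alpha$ by a sufficiently small multiple of $\alpha/C$ gives the time $O(nU^\alpha)$.
\end{proof}

The penetration depth requires only a change of notation.

\begin{proof}[Proof of Theorem~\ref{thm:depth}]
Let $h_1$ and $h_2$ be the support functions of the two polytopes. The penetration depth is the minimum of $(h_1(u)+h_2(-u))/\|u\|$ over $u\ne0$. Let the normal fan of the first polytope carry $h_1(u)-z\|u\|$, and let the reflected normal fan of the second carry $h_2(-u)$. Their sum is concave on each cell of the overlay, and the exact algorithm of the previous proof applies.
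\end{proof}

Finally, the terrain problem is a direct instance of Theorem~\ref{thm:overlay}.

\begin{proof}[Proof of Theorem~\ref{thm:terrain}]
The function $f-g$ is linear on each cell of the overlay of the two triangulations. Its minimum is therefore attained at a vertex of one of them or at a crossing. We handle the vertices by point location in $O(n\log n)$ time. Let the edges of the first triangulation carry $f/U$ and those of the second $-g/U$. These functions are tame. By the separation bound, for $\eps=U^{-C}$ with $C$ a large enough constant, every crossing is $\eps$-interior and distinct values differ by more than $\eps$. Theorem~\ref{thm:overlay} then returns a crossing of exactly minimum value. The maximum is found by exchanging $f$ and $g$.
\end{proof}

\end{document}
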